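# Centralisers of arbitrary subgroups of $\mathrm{Out}(F_N)$: finiteness properties and a chain condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andrew, Guerch, Horbez and Wade recently showed that, for a finitely generated free group $F$, the centraliser of a single element of $\mathrm{Out}(F)$ or $\mathrm{Aut}(F)$ is of type VF. We prove this for the centraliser of any subgroup, together with a relative version for arbitrary extensions of $F$ and arbitrary peripheral families. We also prove that $\mathrm{Out}(F)$ satisfies the minimal condition on centralisers. Both results come from a splitting of $F$ preserved by the subgroup and, virtually, by its centraliser.

## 1. Introduction

A group is *of type VF* if it has a finite-index subgroup with a finite classifying space. Such a group is in particular finitely presented. For a finitely generated free group $F$, the group $\mathrm{Out}(F)$ is of type VF [CV86], and one would like to know which of its naturally defined subgroups share this property.

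Andrew, Guerch, Horbez and Wade [AGHW] settled the question for the centraliser of one element. The centraliser of a subgroup is an intersection of such groups, and finiteness properties do not pass to intersections: already in $F_2\times\mathbb Z\subseteq\mathrm{Out}(F_3)$, two finitely generated free subgroups can meet in an infinitely generated one. We show that this never happens for centralisers.

**Theorem 1.1.** *Let $F$ be a finitely generated free group.*

1. *The centraliser in $\mathrm{Out}(F)$ of any subgroup of $\mathrm{Out}(F)$ is of type VF.*
2. *The centraliser in $\mathrm{Aut}(F)$ of any subgroup of $\mathrm{Aut}(F)$ is of type VF.*

Our second result is familiar for linear groups, although $\mathrm{Out}(F)$ is not linear in general.

**Theorem 1.2.** *Every subset of $\mathrm{Out}(F)$ or $\mathrm{Aut}(F)$ has a finite subset with the same centraliser. Equivalently, every descending chain of centralisers in these groups stabilises.*

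### 1.1. Earlier work

**Finite subgroups.** Their centralisers are of type VF by Krstić–Vogtmann [KV93]. Bestvina, Feighn and Handel proved a relative version, and asked under what conditions it holds for more general data [BFH23, Section 2].

**Cyclic subgroups.** Fully irreducible elements were treated in [BFH97], Dehn twists in [RW15], and linearly growing elements in [AM24]. The case of an arbitrary element is [AGHW, Theorem 1.1]. To our knowledge, even finite generation was open for the centraliser of two elements.

**Chain conditions.** These are due to Martino and Ventura for fixed subgroups of $F$, and to Guirardel and Levitt for McCool groups; see [GL16]. We use both.

### 1.2. From centralisers to extensions: main theorem

The theorems are trivial when $F$ is cyclic, so from now on $F$ is non-abelian. We identify $F$ with $\mathrm{Inn}(F)$. For a subgroup $X\subseteq\mathrm{Out}(F)$, we write $C(X)$ for its centraliser and $\tilde X$ for its preimage in $\mathrm{Aut}(F)$.

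A *pair* $(H,\mathcal K)$ consists of a subgroup $H\subseteq\mathrm{Out}(F)$ and a family $\mathcal K$ of subgroups of $\tilde H$, with no finiteness assumptions. Set
$$C(H;\mathcal K)=\{\Psi\in C(H):\text{ each }K\in\mathcal K\text{ is centralised by some representative of }\Psi\}.$$
This group is unchanged if members of $\mathcal K$ are replaced by $\tilde H$-conjugates. The groups $C(1;\mathcal K)$ are the McCool groups of $F$.

A sequence of pairs $(H_j,\mathcal K_j)$ is *increasing* if $H_j\subseteq H_{j+1}$ and each member of $\mathcal K_j$ lies in a member of $\mathcal K_{j+1}$. A descending sequence of groups *virtually stabilises* if, from some point on, each term has finite index in the previous one.

**Theorem 1.3.**

1. *For every pair $(H,\mathcal K)$, the group $C(H;\mathcal K)$ is of type VF.*
2. *For every increasing sequence of pairs, the sequence $C(H_j;\mathcal K_j)$ virtually stabilises.*

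If $F$ is normal in a group $G$, let $\mathrm{Aut}^+(G,F)$ be the group of automorphisms of $G$ that preserve $F$ and induce the identity on $G/F$.

**Corollary 1.4.** *Let $G$ be any group containing $F$ as a normal subgroup, and let $\mathcal K$ be any family of subgroups of $G$. The elements of $\mathrm{Aut}^+(G,F)$ that act on each $K\in\mathcal K$ as conjugation by an element of $F$ form a group of type VF. Its quotient by $F$ is also of type VF.*

This is a counterpart, for arbitrary quotients, of the fibre-preserving half of [AGHW, Theorem 1.4]. There $G/F\cong\mathbb Z$, the family is finite and consists of finitely generated groups, and one works modulo all inner automorphisms of $G$. That theorem also covers automorphisms that move the fibre, which we do not consider.

### 1.3. Invariant trees and strategy of proof

As in [AGHW], we look for a *dévissage*: an invariant tree whose vertex groups either are simpler or carry few automorphisms. The trees of [AGHW] are attached to one element $\Phi$, and the other elements of $H$ have no reason to preserve them. We proceed in three steps.

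**Step 1.** Using limiting trees and JSJ trees of individual elements of $H$, we prove an alternative. Either the derived subgroup of a finite-index subgroup of the centraliser preserves a free splitting, or there is a suitable $H$-invariant cyclic splitting.

**Step 2.** We take a deep term $D$ of the derived series of this finite-index subgroup, and cover the splitting by the fixed trees of lifts of $D$ to $\mathrm{Aut}(F)$. The skeleton of this covering is $H$-invariant because $H$ normalises $D$. All members of $\mathcal K$ turn out to be elliptic in it.

**Step 3.** We describe $C(H;\mathcal K)$ in terms of twists and vertex groups, and induct on the rank of $F$ and the growth of $H$.

Using a transverse covering to make peripheral subgroups elliptic is an idea of [AGHW, Section 7], although our covering is different. For free splittings, Step 2 adapts the canonical splitting of Guirardel and Horbez [GH, Part II]. Step 3 follows Levitt [Lev05].

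**Organisation of the paper.** Section 2 gives background. Section 3 derives the other statements from Theorem 1.3, and Section 4 treats finite $H$. After preliminaries on trees in Section 5, we build the dévissage in Sections 6–8. Section 9 carries out Step 3, and Section 10 concludes.

## 2. General background

### 2.1. Subgroups of $\mathrm{Out}(F)$

Let $\mathrm{IA}_3$ be the kernel of the action of $\mathrm{Out}(F)$ on $H_1(F;\mathbb Z/3)$. It is torsion free [BT68]. The group $\mathrm{Aut}(F)$ embeds in $\mathrm{Out}(F*\mathbb Z)$. For $X\subseteq\mathrm{Aut}(F)$, the fixed subgroup $\mathrm{Fix}(X)$ is the centraliser of $X$ in $F$. We write $X^{(j)}$ for the $j$-th derived subgroup of a group $X$.

**Theorem 2.1.**

1. [BFH04] *Virtually solvable subgroups of $\mathrm{Out}(F)$, and hence of $\mathrm{Aut}(F)$, are finitely generated and virtually abelian.*
2. (Gersten [Ger87], Martino–Ventura; see [GL16, Theorem 1.8]) *The subgroups $\mathrm{Fix}(X)$ are finitely generated, and strict chains of them have bounded length.*
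3. [GL16, Theorem 1.5, Corollary 1.6] *Every McCool group equals $C(1;\mathcal A)$ for a finite family $\mathcal A$ of cyclic subgroups. Descending chains of McCool groups stabilise.*
4. [BFH23, Theorem 2.4] *If $H$ is finite and $\mathcal A$ is a finite family of finitely generated subgroups of $F$, then $C(H;\mathcal A)$ is of type VF.*
5. [Gue25] *If $\Phi,\Psi\in\mathrm{IA}_3$ and $\Phi^m=\Psi^m$ for some $m\ge1$, then $\Phi=\Psi$.*

### 2.2. Growth

Let $\mathrm{Poly}(\Phi)$ be the set of elements of $F$ whose conjugacy class grows at most polynomially under $\Phi$, and let $\mathrm{Poly}(H)=\bigcap_{\Phi\in H}\mathrm{Poly}(\Phi)$. Growth can be measured in any finitely generated subgroup preserved by a representative of a power of $\Phi$ [AGHW, Lemma 2.3].

**Theorem 2.2.**

1. [Lev09, Proposition 1.4] *There is a finite malnormal family $\mathcal P(\Phi)$ of non-trivial finitely generated subgroups such that $g\neq1$ lies in $\mathrm{Poly}(\Phi)$ if and only if it is conjugate into a member of $\mathcal P(\Phi)$.*
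2. [GaL, DL22, Gho23] *If $\Phi$ grows exponentially, then $F\rtimes_\Phi\mathbb Z$ is hyperbolic relative to the normalisers of the members of $\mathcal P(\Phi)$.*
3. [Gue23] *Every subgroup $H\subseteq\mathrm{Out}(F)$ contains an element $\Phi$ with $\mathrm{Poly}(\Phi)=\mathrm{Poly}(H)$.*

By (1), $F$ is hyperbolic relative to $\mathcal P(\Phi)$. A non-trivial subgroup contained in $\mathrm{Poly}(\Phi)$ has no loxodromic element, so it is parabolic. Thus the set $\mathrm{Poly}(\Phi)$ determines $\mathcal P(\Phi)$ up to conjugacy.

Put $\tau(H)=0$ if $H$ is finite, $\tau(H)=2$ if $H$ contains an exponentially growing element, and $\tau(H)=1$ otherwise. The *complexity* of $(F,H)$ is $(\operatorname{rank}F,\tau(H))$, ordered lexicographically.

### 2.3. Groups of type VF

Type VF passes to subgroups and overgroups of finite index. Having a finite classifying space (*type F*) is stable under extensions.

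**Lemma 2.3.** *Let $1\to A\to B\to Q\to1$ be exact. Then $B$ is of type VF in each of the following cases.*

1. *$B$ is virtually torsion free, $Q$ is of type VF, and $A$ is a finite direct product of finitely generated free groups and finitely generated abelian groups.*
2. *$A$ is of type VF and $Q$ is virtually polycyclic.*

*Proof.* (1) Take a torsion-free finite-index subgroup $B_0$ whose image in $Q$ is of type F. Then $A\cap B_0$ embeds with finite index in a finite product of finitely generated free groups. So $A\cap B_0$ and $B_0$ are of type F.

(2) Since $A$ is finitely generated, it has a characteristic finite-index subgroup $A_0$ of type F. The virtually polycyclic group $B/A_0$ has a poly-$\mathbb Z$ subgroup of finite index, whose preimage in $B$ is of type F. ∎

## 3. Centralisers and automorphisms of extensions

The following standard dictionary is used for cyclic quotients in [AM24, AGHW].

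**Lemma 3.1.** *Let $F$ be normal in $G$, let $\iota:G\to\mathrm{Aut}(F)$ be the conjugation action, and let $H$ be the image of $G$ in $\mathrm{Out}(F)$. Restriction to $F$ is an isomorphism $\mathrm{Aut}^+(G,F)\to\widetilde{C(H)}$. The extension of $\psi$ fixes $g\in G$ if and only if $\psi$ commutes with $\iota(g)$.*

*Proof.* As $F$ has trivial centre, $G$ is identified with the subgroup of $\tilde H\times G/F$ of pairs whose coordinates have the same image in $H$. Conjugating the first coordinate by $\psi\in\widetilde{C(H)}$ preserves this subgroup and extends $\psi$.

Conversely, if $\alpha\in\mathrm{Aut}^+(G,F)$ restricts to $\psi$, then $\iota(\alpha(g))=\psi\iota(g)\psi^{-1}$ and $\alpha(g)\in gF$. So $\psi\in\widetilde{C(H)}$ and $\alpha$ has the form just described. ∎

**Lemma 3.2.** *Let $A$ be a subgroup of $\tilde H$, and let $B$ be the centraliser of $A\cap F$ in $\widetilde{C(H)}$.*

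1. *If $A\cap F$ is non-abelian, then $B$ centralises $A$.*
2. *Suppose $A\cap F$ is non-trivial and lies in a maximal cyclic subgroup $\langle c\rangle$ of $F$. Then either $B$ centralises $A$, or there is a homomorphism $m:B\to\mathbb Z$ with $m(c)=2$ whose kernel centralises $A$.*

*Proof.* For $\psi\in B$ and $a\in A$, the commutator $[\psi,a]$ lies in $F$ and centralises $A\cap F$. This proves (1).

In case (2) we get $[\psi,a]\in\langle c\rangle$, and also $\psi(c)=c$ and $a(c)=c^{\pm1}$. If $a(c)=c$, then $[\psi,a]$ is central in $\langle\psi,a\rangle$. This group is therefore nilpotent, hence virtually abelian by Theorem 2.1(1). Thus $[\psi,a]^{n^2}=[\psi^n,a^n]=1$ for some $n\geq1$, and $[\psi,a]=1$. If some $a_0\in A$ inverts $c$, define $m$ by $\psi a_0\psi^{-1}=c^{m(\psi)}a_0$. ∎

*Proof of Theorem 1.1 and Corollary 1.4 from Theorem 1.3.* For $\mathrm{Out}(F)$, take $\mathcal K=\emptyset$. If $K\subseteq\mathrm{Aut}(F)$ has image $H$ in $\mathrm{Out}(F)$, there is an exact sequence
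$$1\to\mathrm{Fix}(K)\to C_{\mathrm{Aut}(F)}(K)\to C(H;\{K\})\to1,$$
and Lemma 2.3(1) applies. By Lemma 3.1, the group in Corollary 1.4 is the preimage of $C(H;\iota(\mathcal K))$ in $\mathrm{Aut}(F)$, so Lemma 2.3(1) applies again. ∎

*Proof of Theorem 1.2 from Theorem 1.3.* The property passes to subgroups, so it suffices to treat $\mathrm{Out}(F)$. Enumerate the subset, and let $H_j$ be generated by its first $j$ elements. Choose $i$ so that $C(H_j)$ has finite index in $C(H_i)$ for all $j\ge i$.

Let $\Psi\in C(H_i)\cap\mathrm{IA}_3$ and $h\in H_j$. Then $\Psi^m=(h\Psi h^{-1})^m$ for some $m\geq1$, so $\Psi$ commutes with $h$ by Theorem 2.1(5). Hence every $C(H_j)$ contains the finite-index subgroup $C(H_i)\cap\mathrm{IA}_3$ of $C(H_i)$, and the sequence stabilises. ∎

## 4. Finite monodromy

**Proposition 4.1.** *Theorem 1.3(1) holds if $H$ is finite, and Theorem 1.3(2) holds if $\bigcup H_j$ is finite.*

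*Proof.* Let $H$ be finite, let $\mathcal A=\{K\cap F:K\in\mathcal K\}$, and let $Z'=C(H)\cap C(1;\mathcal A)$. By Theorem 2.1(3,4), $Z'$ is of type VF, and descending sequences of such groups stabilise when $H$ is fixed. It therefore suffices to show that $C(H;\mathcal K)$ has finite index in $Z'$. We sort the members $K\in\mathcal K$ into three types.

If $K\cap F$ is non-abelian, then $K$ imposes no further condition, by Lemma 3.2(1).

If $K\cap F\cong\mathbb Z$, then $K$ cuts out a subgroup of index at most $2$ in $Z'$. Indeed, in Lemma 3.2(2), if $m(\psi)=2k$ then $c^{-k}\psi$ centralises $K$. Since $Z'$ is finitely generated, it has only finitely many subgroups of index at most $2$.

If $K\cap F=1$, then $K$ is finite. The virtually free group $\tilde H$ has finitely many $F$-conjugacy classes of finite subgroups equipped with an ordering of their elements. The group $Z'$ permutes these classes, and the kernel of this action satisfies all the conditions of this type. ∎

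## 5. More background on actions on trees

### 5.1. Splittings and their stabilisers

A *splitting* is a simplicial tree $S$ with a minimal $F$-action, without inversions and with finitely generated edge stabilisers. Then $S/F$ is finite and vertex stabilisers are finitely generated. Subscripts denote stabilisers. If $S$ is not a point, we call it *free* when all $F_e$ are trivial, and a *$\mathbb Z$-splitting* when all $F_e$ are infinite cyclic.

In these two cases, a non-trivial $g\in F$ fixes only finitely many edges. Indeed, if $g$ fixes $e$ and $he$ with $h\in F$, then $h$ lies in the maximal cyclic subgroup containing $g$, and the orbit of $e$ under that subgroup is finite.

A splitting is never a line, because $F$ has no non-trivial finitely generated normal subgroup of infinite index. Hence, if $X\subseteq\mathrm{Out}(F)$ preserves $S$, the action of $F$ extends uniquely to $\tilde X$. We write $X^v$ for the image of $\tilde X_v$ in $\mathrm{Out}(F_v)$. If $X$ acts trivially on $S/F$ (orientations included), then $X=\tilde X_x/F_x$ for every vertex or edge $x$. This gives restriction maps $\rho_x:X\to\mathrm{Out}(F_x)$.

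We say that $X$ fixes a free splitting or $\mathbb Z$-splitting $S$ *purely* if it preserves $S$, acts trivially on $S/F$, and each $\tilde X_e$ centralises $F_e$. Any group preserving $S$ has a finite-index subgroup that fixes it purely.

If $S$ is free with no vertex of valence two, then any $X\subseteq\mathrm{IA}_3$ preserving $S$ fixes it purely. Indeed, the vertex groups span independent subspaces of $H_1(F;\mathbb Z/3)$. So $X$ fixes the vertices of $S/F$ with non-trivial group, which include all those of degree at most two. A graph automorphism that fixes these vertices and acts trivially on $H_1(S/F;\mathbb Z/3)$ is the identity.

**Lemma 5.1.** *Let $X$ purely fix a free splitting or $\mathbb Z$-splitting $S$. If every element of a subgroup $L\subseteq\tilde X$ is elliptic in $S$, then $L$ is elliptic.*

*Proof.* Otherwise there is a ray $r$ such that each element of $L$ fixes a subray. Let $r_n$ be $r$ with its first $n$ edges removed, and let $L_n\subseteq L$ be its pointwise stabiliser. We claim that $\mathrm{Fix}(L_n)$ contains a hyperbolic element.

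If $S$ is free, choose distinct, coherently oriented edges $e,ge$ of $r_n$, with $g\in F$. Then $g$ is hyperbolic. For $\alpha\in L_n$ we have $\alpha(g)e=ge$, so $\alpha(g)=g$. If $S$ is a $\mathbb Z$-splitting, choose edges $e,e'$ of $r_n$ so far apart that $F_e$ and $F_{e'}$ have disjoint fixed trees. The product of their generators is hyperbolic and fixed by $L_n$.

By Theorem 2.1(2), the sequence $\mathrm{Fix}(L_n)$ stabilises. So $L=\bigcup L_n$ centralises a hyperbolic element, and acts on its axis by translations. These translations are trivial, a contradiction. ∎

### 5.2. Refinements

Let $|S|$ be the number of $F$-orbits of edges of $S$ once vertices of valence two are forgotten. Among splittings whose edge groups are all trivial, or all maximal cyclic, $|S|$ is bounded in terms of the rank of $F$ [BF91]. The next lemma is an equivariant form of [GL17, Proposition 2.2].

**Lemma 5.2.** *Let $X$ purely fix $S$ and $S'$, each a free splitting or a $\mathbb Z$-splitting. Suppose that $\tilde X_e$ is elliptic in $S'$ for every edge $e$ of $S$. Then there is an $X$-invariant splitting $\hat S$ collapsing onto $S$ with the following properties.*

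1. *Each edge group of $\hat S$ is an edge group of $S$ or has the form $F_v\cap F_{e'}$, for a vertex $v$ of $S$ and an edge $e'$ of $S'$. Every edge $e'$ occurs in this way.*
2. *A subgroup of $F$ that is elliptic in $S$ and $S'$ is elliptic in $\hat S$.*
3. *If $|\hat S|\le|S|$, there is an $\tilde X$-equivariant map $S\to S'$.*

*Proof.* Equivariantly choose vertices $p_e\in S'$ fixed by $\tilde X_e$. Take a copy $\{v\}\times S'$ for each vertex $v$ of $S$, and join $(v,p_e)$ to $(w,p_e)$ for each edge $e=vw$. This is an $\tilde X$-tree. Let $\hat S$ be its $F$-minimal subtree, which is $\tilde X$-invariant since $F$ is normal.

By minimality, $\hat S$ projects onto both $S$ and $S'$, which gives (1). A subgroup fixing $(v,p)$ fixes its projection to $\hat S$, which gives (2). If $|\hat S|\le|S|$, then no segment between consecutive branch points is entirely collapsed in $S$. So $S$ is equivariantly homeomorphic to $\hat S$, and (3) follows. ∎

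### 5.3. The canonical JSJ tree

**Theorem 5.3** ([GL15, Section 3.3 and Proposition 4.1]). *Let $\Gamma$ be torsion free, and hyperbolic and one-ended relative to a finite family $\mathcal P$ of infinite, finitely generated, proper subgroups. There is a minimal $\Gamma$-tree relative to $\mathcal P$, invariant under all automorphisms that permute the conjugacy classes in $\mathcal P$. Each edge joins a vertex with elementary (cyclic or parabolic) stabiliser to one with non-elementary stabiliser. Each non-elementary vertex $v$ is of one of two kinds.*

- *Rigid: a finite-index subgroup of $\mathrm{Out}(\Gamma,\mathcal P)$ restricts trivially to $\mathrm{Out}(\Gamma_v)$.*
- *Quadratically hanging (QH): $\Gamma_v=\pi_1(\Sigma)$ for a compact hyperbolic surface $\Sigma$. Incident edge groups and parabolic elements of $\Gamma_v$ lie in boundary subgroups. A finite-index subgroup of $\mathrm{Out}(\Gamma,\mathcal P)$ restricts to mapping classes of $\Sigma$.*

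## 6. From limiting trees and JSJ trees to a first splitting

Fix an increasing sequence of pairs $(H_j,\mathcal K_j)$, possibly constant, such that $H=\bigcup H_j$ is infinite. Put $Z_j=C(H_j;\mathcal K_j)$.

Call a subgroup of $\mathrm{Out}(F)$ *ample* if it contains a finite-index subgroup of some $Z_j$. Ampleness passes to finite intersections and to finite-index subgroups, and $C(\Phi)$ is ample for every $\Phi\in H$. A splitting is *stable* if its stabiliser is ample. The group $H$ permutes the stable splittings.

**Proposition 6.1.** *There is an ample group $W$ for which one of the following holds.*

- **(A)** *$[W,W]$ preserves a free splitting.*
- **(B)** *$W$ purely fixes an $H$-invariant $\mathbb Z$-splitting $J$. For each vertex $v$ with $F_v$ non-abelian, either $\tau(H^v)<\tau(H)$ or $\rho_v(W)$ is virtually cyclic.*

### 6.1. Polynomial growth

A polynomially growing $\Phi$ of infinite order has a *limiting tree* $T_\Phi$ ([CL95, BFH05]; see [AGHW, Theorem 6.1]). As a simplicial tree, it does not depend on the point of Outer space used to take the limit, so it is $C(\Phi)$-invariant. If the growth is superlinear, $T_\Phi$ is a free splitting. If it is linear, $T_\Phi$ is the Bass–Serre tree of the efficient representative of a Dehn twist power of $\Phi$. Its edge groups are then maximal cyclic, and its elliptic elements have $\Phi$-periodic conjugacy classes.

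For linearly growing $\Phi,\Psi$, the *edge-twist digraph* has as vertices the edge orbits of $T_\Phi$ and of $T_\Psi$. It has an arrow $e\to f$ when a generator of $F_e$ is hyperbolic in the other tree and its axis crosses the orbit of $f$.

**Theorem 6.2** (Bering [Ber]). *If this digraph has a directed cycle, then $\langle\Phi,\Psi\rangle$ contains an exponentially growing element.*

*Proof of Proposition 6.1 when $\tau(H)=1$.* We may assume that no free splitting is stable, since otherwise (A) holds. Each $T_\Phi$ with $\Phi\in H$ is stable, so all infinite-order elements of $H$ grow linearly.

**Claim.** *Let $S,S'$ be stable $\mathbb Z$-splittings with maximal cyclic edge groups, and suppose that the edge groups of $S$ are elliptic in $S'$. Then the edge groups of $S'$ are elliptic in $S$. Moreover, Lemma 5.2 yields a stable $\hat S$, each of whose edge groups is an edge group of $S$ or $S'$.*

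Let $X$ be an ample group fixing both trees purely. For an edge $e$ of $S$, the group $\tilde X_e$ preserves the finite fixed tree of $F_e$ in $S'$, so it is elliptic. Thus Lemma 5.2 applies. No edge group of $\hat S$ is trivial, or else $\hat S$ would collapse to a stable free splitting. Vertex groups of $S$ are root-closed, because its edge groups are. So each edge group of $\hat S$ of the form $F_v\cap F_{e'}$ equals $F_{e'}$. As every $e'$ occurs, the claim follows.

Let $\mathcal C$ be the set of edge groups of all the trees $T_\Phi$, for $\Phi\in H$ of infinite order. We show that each member of $\mathcal C$ is elliptic in each of these trees. If not, some edge-twist digraph has an arrow $e\to f$. Let $T_e$ and $T_f$ be the collapses that retain only these orbits; both are stable. Since $F_e$ is not elliptic in $T_f$, the claim shows that $F_f$ is not elliptic in $T_e$. So there is an arrow $f\to e$, contradicting Theorem 6.2.

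Let $\mathcal S$ be the set of stable $\mathbb Z$-splittings with edge groups in $\mathcal C$ in which all members of $\mathcal C$ are elliptic. This set is $H$-invariant, contains every $T_\Phi$, and is closed under the refinement in the claim. Choose $S\in\mathcal S$ with $|S|$ maximal. By Lemma 5.2(3), $S$ maps equivariantly to every member of $\mathcal S$, and so does each $H$-translate of $S$. In particular, these translates all have the same elliptic subgroups.

Let $J$ be the tree of cylinders of $S$. Its vertices are the non-cyclic vertex groups of $S$ and the edge groups of $S$, joined according to inclusion. It is a stable $\mathbb Z$-splitting, and it depends only on the elliptic subgroups of $S$ [GL11]. Hence it is $H$-invariant.

A non-abelian vertex group $F_v$ of $J$ is elliptic in every $T_\Phi$. So no conjugacy class of $F_v$ grows under any element of $H^v$. Thus $H^v$ is a torsion subgroup of $\mathrm{Out}(F_v)$, hence finite, and (B) holds. ∎

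### 6.2. Exponential growth

*Proof of Proposition 6.1 when $\tau(H)=2$.* Choose $\Phi\in H$ with $\mathrm{Poly}(\Phi)=\mathrm{Poly}(H)$, and let $\mathcal P=\mathcal P(\Phi)$. Then $\Phi$ grows exponentially. Both $H$ and $C(\Phi)$ preserve $\mathrm{Poly}(\Phi)$, so they permute the conjugacy classes in $\mathcal P$.

**Case 1: $F$ is one-ended relative to $\mathcal P$.** Let $J$ be the tree given by Theorem 5.3 for $(F,\mathcal P)$. It is preserved by $H$ and $C(\Phi)$.

There is no rigid vertex. Indeed, a power of $\Phi$ would act trivially on its group, which would then lie in $\mathrm{Poly}(\Phi)$ and be elementary. So every edge meets a QH vertex, and $J$ is a $\mathbb Z$-splitting or a point.

If $F_v$ is non-abelian and parabolic, then $F_v\subseteq\mathrm{Poly}(H)$, so $\tau(H^v)\le1$. Let $W$ be a finite-index subgroup of $C(\Phi)$ that restricts to mapping classes at the QH vertices, and that fixes $J$ purely if $J$ is not a point. At a QH vertex $v$, a power of $\Phi$ induces a mapping class whose periodic conjugacy classes are parabolic, hence peripheral. This mapping class is pseudo-Anosov, so its centraliser is virtually cyclic, and so is $\rho_v(W)$.

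This proves (B), unless $J$ is a point. In that case $W$ is virtually cyclic, and an abelian finite-index subgroup satisfies (A).

**Case 2: $F$ has a free splitting $R$ relative to $\mathcal P$.** We prove (A). The group $M=\widetilde{\langle\Phi\rangle}\cong F\rtimes_\Phi\mathbb Z$ is torsion free and one-ended. Let $T$ be its tree from Theorems 2.2(2) and 5.3. The group $\widetilde{C(\Phi)}$ acts on $M$ by conjugation, and therefore acts on $T$.

Since $F$ is normal and non-elementary in $M$, it acts minimally on $T$, and so cocompactly. It follows that no $M_e$ is contained in $F$. In particular, $F_e=1$ whenever $M_e$ is cyclic.

If some $F_e$ is trivial, collapse all edges with non-trivial $F$-stabiliser. This gives a $C(\Phi)$-invariant free splitting, and we are done. So assume that all $F_e$ are non-trivial. Then no $M_e$ is cyclic. As $M$ is not the fundamental group of a hyperbolic surface, all vertices are rigid or parabolic. Each $F_e$ is conjugate into a member of $\mathcal P$, so it fixes a unique vertex $p_e$ of $R$.

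Some $F_v$ is not elliptic in $R$. Otherwise each would fix a unique point, these points would agree for adjacent vertices, and $F$ would fix their common value. Such a vertex $v$ must be rigid.

Let $W$ be a finite-index subgroup of $C(\Phi)$ that acts trivially on $T/F$ and has trivial image in $\mathrm{Out}(M_v)$. As $M_v$ has trivial centre, each $\psi\in\tilde W_v$ acts on $M_v$ as conjugation by a unique element $r(\psi)\in M_v$. The map $r$ is a homomorphism, equal to the identity on $F_v$. Put $D=[W,W]$. Since $\tilde D_v=F_v[\tilde W_v,\tilde W_v]$ and $M_v/F_v$ is abelian, we have $r(\tilde D_v)=F_v$.

Let $\tilde D_v$ act on $R$ through $r$. For each edge $e$ at $v$, the group $r(\tilde D_e)$ normalises $F_e$, so it fixes $p_e$. We may therefore refine the $\tilde D$-tree $T$ by replacing each vertex in the orbit of $v$ with a copy of $R$. Now collapse all the original edges. The result is a $\tilde D$-tree in which $F$ has trivial edge stabilisers and $F_v$ is not elliptic. Its $F$-minimal subtree is a $D$-invariant free splitting. ∎

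## 7. A transverse covering by fixed trees

Let $(D_j)_{j\geq1}$ be subgroups of $\mathrm{Out}(F)$ with $D_{j+1}\subseteq[D_j,D_j]$. Let $S$ be a free splitting or $\mathbb Z$-splitting that is purely fixed by $D_j$ for large $j$. We consider only such $j$. A *lift* of $D_j$ is a subgroup of $\tilde D_j$ that maps isomorphically onto $D_j$. For a lift $A$ and $k\ge j$, the group $A_k=A\cap\tilde D_k$ is a lift of $D_k$.

### 7.1. The covering

**Lemma 7.1.** *There is an $F$-invariant partition $\mathcal Y$ of the edges of $S$ into subtrees such that the following hold for all large $j$.*

1. *Two distinct edges lie in the same member of $\mathcal Y$ if and only if some lift of $D_j$ fixes both.*
2. *If $Y\in\mathcal Y$ is not a single edge, some lift $A$ of $D_j$ fixes $Y$ pointwise and satisfies $F_Y=\mathrm{Fix}(A)$.*

*Proof.* Suppose that two lifts $A,A'$ of $D_j$ fix an edge $e$. Since $F_e$ is central in the stabiliser of $e$ in $\tilde D_j$, the two sections differ by a homomorphism $D_j\to F_e$. As $F_e$ is abelian,
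$$A_{j+1}=A'_{j+1}.\tag{$*$}$$
Write $e\sim e'$ if $e=e'$ or a lift of some $D_j$ fixes both. By $(*)$ this is an equivalence relation. It is $F$-invariant and its classes are subtrees. Let $\mathcal Y$ be the set of classes.

Let $Y$ be a class with more than one edge, and let $A$ be a lift fixing an edge $e$ of $Y$. By $(*)$, $Y$ is the increasing union of the fixed trees of the $A_k$. So each $\mathrm{Fix}(A_k)$ preserves $Y$.

Conversely, let $g\in F_Y$. For large $k$, both $A_k$ and $gA_kg^{-1}$ fix $ge$, so $g$ normalises $A_{k+1}$ by $(*)$. Then $[g,A_{k+1}]\subseteq A_{k+1}\cap F=1$. Hence $F_Y=\bigcup_k\mathrm{Fix}(A_k)$, and by Theorem 2.1(2) this equals $\mathrm{Fix}(A_k)$ for large $k$.

Edges of $Y$ in the same $F$-orbit are in the same $F_Y$-orbit, so $Y/F_Y$ is finite. For large $k$, the group $A_k$ fixes an edge in each orbit and commutes with $F_Y$, so it fixes $Y$ pointwise. Since $\mathcal Y/F$ is finite, one threshold works for all $Y$. This gives (2), and (1) follows. ∎

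Let $U$ be the *skeleton* of $\mathcal Y$. Its vertex set is $V_0\sqcup\mathcal Y$, where $V_0$ consists of the vertices of $S$ lying in at least two members of $\mathcal Y$, and $x$ is joined to $Y$ when $x\in Y$. It is a minimal $F$-tree [Gui04, Lemma 4.9], possibly a point. Its edge groups $F_x\cap F_Y$ are finitely generated, by Theorem 2.1(2) and Howson's theorem. So $U$ is a splitting.

For the rest of this section, fix $j\geq1$ large enough for Lemma 7.1, and put $D=D_j$.

### 7.2. Invariance of the skeleton

**Lemma 7.2.** *Let $\Theta\in\mathrm{Out}(F)$ normalise $D$. Then $\Theta$ preserves $U$ and its bipartition in each of the following cases.*

1. *$\Theta$ preserves $S$.*
2. *$S$ is free, and $|S|$ is maximal among $D$-invariant free splittings.*

*Proof.* Case (1) follows from Lemma 7.1(1). In case (2), let $S'$ be the image of $S$ under $\Theta$. It is purely fixed by $D$, and $|S'|=|S|$.

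*Edge stabilisers of $S$ in $\tilde D$ are elliptic in $S'$.* For an oriented edge $e$ of a free splitting, let $\partial e\subseteq\partial F$ be the limit set of $\{g\in F:gx\text{ lies beyond }e\}$. This set does not depend on the vertex $x$, so it is natural under automorphisms preserving the splitting. Refining the splitting to a tree with a free cocompact action shows two things. First, $\partial e$ and $\partial\bar e$ partition $\partial F$ into non-empty clopen sets. Second, along any ray the sets $\partial e$ decrease to a single point.

Suppose that $\alpha\in\tilde D$ fixes an edge $e$ of $S$ and is hyperbolic in $S'$. Let $e'$ be an edge of its axis, oriented in the direction of translation. The sets $\alpha^n(\partial e')$ decrease to a point, so one of them lies in $\partial e$ or in $\partial\bar e$, say in $\partial e$. As $\partial e$ is $\alpha$-invariant, it contains $\alpha^n(\partial e')$ for all $n\in\mathbb Z$. The union of these sets misses only one point of $\partial F$, whereas $\partial\bar e$ is infinite. This contradiction, together with Lemma 5.1, shows that $\tilde D_e$ is elliptic in $S'$.

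By Lemma 5.2 and maximality, there is a $\tilde D$-equivariant map $f:S\to S'$. By symmetry there is also one $f':S'\to S$. We may assume that both send vertices to vertices and edges to geodesic segments.

*The two skeleta coincide.* Let $\mathcal E$ be the set of stabilisers in $\tilde D$ of edges of $S$. Each is a lift of $D$, so there is no proper inclusion between them, and $\mathcal Y$ is the set of their fixed trees. For a vertex $x$, let $\mathcal E_x$ be the set of members of $\mathcal E$ that fix $x$. If $|\mathcal E_x|\ge2$, then $x$ is their only common fixed point. Thus $U$ is the incidence graph between $\mathcal E$ and the sets $\mathcal E_x$ with at least two elements.

Every edge $e'$ of $S'$ lies in some $f(e)$. Then $\tilde D_e\subseteq\tilde D_{e'}$, and these two lifts are equal. By symmetry, $S$ and $S'$ define the same set $\mathcal E$. Next, $\mathcal E_x\subseteq\mathcal E_{f(x)}\subseteq\mathcal E_{f'f(x)}$. When $|\mathcal E_x|\ge2$, this forces $f'f(x)=x$, so $\mathcal E_x=\mathcal E_{f(x)}$. By symmetry again, $S$ and $S'$ define the same incidence graph. Conjugation by a representative of $\Theta$ therefore preserves it. ∎

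### 7.3. Ellipticity in the skeleton

**Lemma 7.3.** *Let $K,L\subseteq\mathrm{Aut}(F)$ be commuting subgroups that preserve $U$ and its bipartition. If the image of $L^{(j)}$ in $\mathrm{Out}(F)$ is $D$, then $K$ is elliptic in $U$.*

*Proof.* Suppose not. Then $L$ fixes an end $\xi$ of $U$: take the attracting end of a hyperbolic element of $K$ or, if there is none, the unique end fixed by $K$. Every element of $A=L^{(j)}\subseteq[L,L]$ fixes a ray towards $\xi$.

The $V_0$-vertices $x_1,x_2,\dots$ on a ray towards $\xi$ lie in this order on a ray $r$ of $S$. The segments $[x_n,x_{n+1}]$ lie in pairwise distinct members of $\mathcal Y$. The group $A\subseteq\tilde D$ acts on $S$, and each of its elements fixes a subray of $r$.

By Lemma 5.1, $A$ fixes a point of $S$, and hence a whole subray of $r$. In particular $A\cap F=1$. So $A$ is a lift of $D$ that fixes edges in distinct members of $\mathcal Y$, contrary to Lemma 7.1(1). ∎

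## 8. Dévissage

Suppose that $W$ preserves a splitting $U$ and acts trivially on $U/F$. A vertex or edge $x$ is *thin* for $W$ if $\rho_x(W)$ is virtually solvable. This is automatic when $F_x$ is cyclic or trivial.

**Theorem 8.1.** *Let $(H_j,\mathcal K_j)$ be an increasing sequence of pairs with $H=\bigcup H_j$ infinite, and let $Z_j=C(H_j;\mathcal K_j)$. There exist an $H$-invariant splitting $U$, an index $i$, and a finite-index subgroup $W\subseteq Z_i$ that preserves $U$ and acts trivially on $U/F$, such that:*

1. *$\tilde H$ acts without inversions, and every member of every $\mathcal K_j$ is elliptic;*
2. *every edge is thin for $W$;*
3. *for every vertex $v$ that is not thin, $(F_v,H^v)$ has smaller complexity than $(F,H)$.*

*Proof.* Let $W_*$ be the intersection of $\mathrm{IA}_3$ with the ample group of Proposition 6.1. Put
$$W_j=W_*\cap Z_j,\qquad D_j=W_j^{(j)}.$$
Then $D_{j+1}\subseteq[D_j,D_j]$, and $W_j$ has finite index in $Z_j$ for large $j$.

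In case (A), choose $S$ without vertices of valence two so as to maximise $|S|$ among free splittings preserved by some $D_j$. In case (B), take $S=J$. In both cases $D_j$ fixes $S$ purely for large $j$. Let $U$ be the skeleton from Section 7.

The groups $H_j$ and $W_j$ normalise $D_j$. By Lemma 7.2, for large $j$ they preserve $U$ and its bipartition. Hence so does $H$. Fix a large $i$, and let $W$ be the kernel of the action of $W_i$ on $U/F$.

Let $K\in\mathcal K_j$; we may assume that $j$ is large. The centraliser $L$ of $K$ in $\tilde W_j$ maps onto $W_j$, so $L^{(j)}$ maps onto $D_j$. Lemma 7.3 now gives (1).

Let $Y\in\mathcal Y$. If $Y$ is a single edge of $S$, then $F_Y$ is cyclic or trivial. Otherwise, by Lemma 7.1(2), a lift of $D_i$ centralises $F_Y$ and fixes the vertex $Y$ of $U$ and all edges at it. The corresponding restriction maps then factor through the solvable group $W/(W\cap D_i)$. Either way, $Y$ and its incident edges are thin. This proves (2).

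Finally, let $v\in V_0$. In case (A), $F_v$ is a proper free factor, so it has smaller rank. In case (B), $v$ is a vertex of $J$, and (3) is given by Proposition 6.1. ∎

## 9. Twists and extension of automorphisms of vertex groups

Let $(H,\mathcal K)$ be a pair and let $G=\tilde H$. Let $U$ be an $H$-invariant splitting, not a point, on which $G$ acts without inversions and in which all members of $\mathcal K$ are elliptic. Let $V'$ be a $G$-invariant set of vertices with $F_v$ non-abelian. Let $\mathcal X$ consist of all edges and all vertices outside $V'$.

For $v\in V'$, let $\mathcal K^v$ consist of the images in $\mathrm{Aut}(F_v)$ of the following groups: the $G_e$ with $e$ incident on $v$, and the $G$-conjugates of members of $\mathcal K$ that fix $v$. Then $(H^v,\mathcal K^v)$ is a pair for $F_v$. Put $C_v=C(H^v;\mathcal K^v)$.

Let $\hat N$ be the group of families $(\psi_x)_{x\in\mathcal X}$ in $\mathrm{Aut}(F)$ such that:

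- all $\psi_x$ represent the same $\Psi\in C(H)$, which preserves $U$, acts trivially on $U/F$, and satisfies $\rho_v(\Psi)\in C_v$ for $v\in V'$;
- $\psi_x$ fixes $x$, and $\psi_{gx}=g\psi_xg^{-1}$ for all $g\in G$.

Let $N$ be the image of $\hat N$ in $\mathrm{Out}(F)$. Say that $\Psi$ is *trivial at $x$* if it has a representative that fixes $x$ and centralises $G_x$. For $\Psi\in C(H)$, this depends only on the $G$-orbit of $x$. An element $\Psi$ as in the first condition lies in $N$ exactly when it is trivial at every $x\in\mathcal X$.

Choose a set $\mathcal V$ of representatives for the $G$-orbits of vertices. For $v\in\mathcal V$, choose a set $E_v$ of representatives for the $G_v$-orbits of edges at $v$. These sets are finite.

**Lemma 9.1.** *There is an exact sequence*
$$1\to\prod_{v\in\mathcal V}\prod_{e\in E_v}\bigl(F_v\cap\mathrm{Fix}(G_e)\bigr)\to\hat N\xrightarrow{(\rho_v)}\prod_{v\in\mathcal V\cap V'}C_v\to1.$$

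*Proof.* For $v\in\mathcal V\setminus V'$, let $B_v=\prod_{e\in E_v}(F_v\cap\mathrm{Fix}(G_e))$. Map $\hat N$ to $B_v$ by $(\psi_e\psi_v^{-1})_{e\in E_v}$. This is a homomorphism because $\psi_v$ centralises $F_v$.

For $v\in\mathcal V\cap V'$, let $B_v$ be the group of tuples $(\beta_e)_{e\in E_v}$ of representatives of a common element of $C_v$ such that $\beta_e$ centralises the image of $G_e$. It maps onto $C_v$, with kernel $\prod_{e\in E_v}(F_v\cap\mathrm{Fix}(G_e))$. Map $\hat N$ to $B_v$ by $(\psi_e|_{F_v})_{e\in E_v}$.

It suffices to show that $\hat N\to\prod_{v\in\mathcal V}B_v$ is bijective.

*Injectivity.* Consider a family in the kernel. At each vertex $v$, the automorphisms $\psi_e$ of the incident edges coincide. Indeed, they equal $\psi_v$ if $v\notin V'$, and otherwise they all centralise the non-abelian group $F_v$. By connectedness, all $\psi_x$ equal a single $\psi$. Equivariance says that $\psi$ centralises $G\supseteq F$, so $\psi=1$.

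*Surjectivity.* From an element of $\prod B_v$ we first produce $\alpha_v\in\mathrm{Aut}^+(G_v,F_v)$, and $a_e\in F_v$ for $e\in E_v$, such that $\alpha_v$ agrees with $\mathrm{ad}_{a_e}$ on $G_e$.

- If $v\notin V'$ and the tuple is $(b_e)$, take $\alpha_v=\mathrm{id}$ and $a_e=b_e^{-1}$.
- If $v\in V'$, extend the $\beta_e$ to $G_v$ by Lemma 3.1. Let $\alpha_v$ be one of them, and define $a_e$ by $\alpha_v=\mathrm{ad}_{a_e}\beta_e$.

The oriented edges of the graph of groups $U/G$ are indexed by $\bigsqcup E_v$. If $\bar e\in E_w$ is the reverse of $e\in E_v$, choose $t_e\in G$ carrying $\bar e$ to $e$ with reversed orientation, in such a way that $t_{\bar e}=t_e^{-1}$. The fundamental groupoid $\Pi$ is generated by the groups $G_v$ and by arrows $s_e$. Its relations are $s_{\bar e}=s_e^{-1}$ and $s_egs_e^{-1}=t_egt_e^{-1}\in G_e$ for $g\in G_{\bar e}$. The morphism $\Pi\to G$ with $s_e\mapsto t_e$ identifies the group of loops at each vertex with $G$.

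The formulas
$$\theta|_{G_v}=\alpha_v,\qquad\theta(s_e)=a_es_ea_{\bar e}^{-1}$$
respect the relations. They define an automorphism of $\Pi$ that commutes with the morphism $\Pi\to G/F$. On loops at $v$, it therefore induces an element of $\mathrm{Aut}^+(G,F)$. By Lemma 3.1, this is conjugation by some $\theta_v\in\widetilde{C(H)}$.

By construction, $\theta_v$ preserves $U$, acts trivially on $U/F$, fixes $v$, and sends $e\in E_v$ to $a_ee$. Moreover $\theta_vt_e=a_et_ea_{\bar e}^{-1}\theta_w$, so all the $\theta_v$ have the same outer class.

Put $\psi_e=a_e^{-1}\theta_v$ for $e\in E_v$, and $\psi_v=\theta_v$ for $v\notin V'$. Each $\psi_x$ fixes $x$ and centralises $G_x$, and $\psi_e=t_e\psi_{\bar e}t_e^{-1}$. So these automorphisms extend equivariantly to an element of $\hat N$ with the prescribed image. ∎

**Corollary 9.2.** *If every $C_v$ is of type VF, then so is $N$.*

*Proof.* The left-hand group in Lemma 9.1 is a finite product of finitely generated free groups, by Theorem 2.1(2) and Howson's theorem. It contains the kernel of $\hat N\to N$. That kernel is abelian, since each $\psi_x$ in such a family lies in the centre of $F_x$. Being also normal, it projects trivially to every non-abelian free factor of the product.

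So the kernel of the surjection $N\to\prod C_v$ is a product of finitely generated free groups and a finitely generated abelian group. Apply Lemma 2.3(1). ∎

**Lemma 9.3.** *We have $N\subseteq C(H;\mathcal K)$. Suppose that a subgroup $W\subseteq C(H;\mathcal K)$ preserves $U$ and acts trivially on $U/F$, and that every $x\in\mathcal X$ is thin for $W$. Then $W\cap N$ is normal in $W$, with virtually polycyclic quotient.*

*Proof.* Let $\Psi\in N$, and let $K\in\mathcal K$ fix a vertex $v$. If $v\notin V'$, then $\psi_v$ centralises $K$. If $v\in V'$, some representative $\psi$ fixes $v$ and commutes with $K$ in restriction to $F_v$. For $k\in K$, the element $[\psi,k]\in F_v$ is then central in $F_v$, hence trivial. So $\Psi\in C(H;\mathcal K)$.

Next, let $\Psi\in W$ be trivial at every $x\in\mathcal X$. We check that $\rho_v(\Psi)\in C_v$ for $v\in V'$, so that $\Psi\in N$. The class $\rho_v(\Psi)$ centralises $H^v$, since $[\tilde W_v,G_v]\subseteq F_v$. Triviality at edges gives the required condition for the groups $G_e$ and their subgroups. Any other conjugate $K\subseteq G_v$ of a member of $\mathcal K$ fixes only $v$. A representative of $\Psi$ centralising $K$ therefore fixes $v$, as required.

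Thus $W\cap N$ is the intersection, over finitely many $G$-orbits of $x\in\mathcal X$, of the subgroups of elements trivial at $x$. Each of these subgroups is normal in $W$, with quotient
$$Q_x=\tilde W_x\big/F_x\,C_{\tilde W_x}(G_x).$$

- If $F_x=1$, then $Q_x$ is trivial, because $[\tilde W_x,G_x]\subseteq F_x$.
- If $F_x\cong\mathbb Z$, a subgroup of index at most $2$ in $\tilde W_x$ centralises $F_x$. Lemma 3.2(2), applied with $A=G_x$, then shows that $Q_x$ is finite.
- If $F_x$ is non-abelian, then $Q_x\cong\rho_x(W)$ by Lemma 3.2(1). This group is finitely generated and virtually abelian by Theorem 2.1(1).

So $W/(W\cap N)$ embeds in a finite product of virtually polycyclic groups. ∎

## 10. Conclusion

*Proof of Theorem 1.3.* We prove both assertions by induction on the complexity of $(F,H)$. In assertion (2), $H$ denotes $\bigcup H_j$. In assertion (1), we regard the pair as a constant sequence. Proposition 4.1 covers finite $H$, so assume that $H$ is infinite. Take $U$, $i$ and $W$ from Theorem 8.1.

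If $U$ is a point, this point is thin. Then $Z_i$ is finitely generated and virtually abelian, and both assertions follow.

Otherwise, let $V'$ be the set of vertices $v$ such that $F_v$ is non-abelian and $(F_v,H^v)$ has smaller complexity than $(F,H)$. This set is $\tilde H$-invariant. All edges and all other vertices are thin for $W$, so Section 9 applies.

**Assertion (1).** By induction, every $C_v$ is of type VF. By Corollary 9.2, so are $N$ and its finite-index subgroup $W\cap N$. Lemmas 9.3 and 2.3(2) show that $W$ is of type VF. Hence so is $C(H;\mathcal K)$.

**Assertion (2).** For $j\ge i$, apply Section 9 to $(H_j,\mathcal K_j)$ with the same $U$ and $V'$. This gives descending sequences of groups $\hat N_j$ and $N_j$. Since $U/F$ is finite, the $\tilde H_j$-orbits of vertices and oriented edges are eventually independent of $j$. We may then use the same sets $\mathcal V$ and $E_v$ for all $j$, so that the exact sequences of Lemma 9.1 are nested.

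Their left-hand terms stabilise, by Theorem 2.1(2). For $v\in V'$, the pairs $(H_j^v,\mathcal K_j^v)$ form an increasing sequence with $\bigcup H_j^v=H^v$, so the right-hand terms virtually stabilise by induction. Hence $(\hat N_j)$ and $(N_j)$ virtually stabilise. Choose $k\geq i$ such that $N_j$ has finite index in $N_k$ for all $j\ge k$.

Put $P_j=W\cap Z_j$, a finite-index subgroup of $Z_j$. For $j\ge k$, the group $P_j\cap N_k$ contains $P_k\cap N_j$, so it has finite index in $P_k\cap N_k$. By Lemma 9.3, the quotient $P_k/(P_k\cap N_k)$ is virtually polycyclic. The images of the $P_j$ in this quotient have eventually constant Hirsch length, so they virtually stabilise. Therefore $(P_j)$ virtually stabilises, and so does $(Z_j)$. ∎

By Section 3, this also completes the proofs of Theorems 1.1 and 1.2 and of Corollary 1.4.
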